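\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{Theorem}[Proposition]{Theorem}
\newtheorem{Corollary}[Proposition]{Corollary}
\newtheorem{Example}[Proposition]{Example}
\newcommand{\FF}{\mathbb F}
\newcommand{\CC}{\mathbb C}
\newcommand{\OL}{\mathcal O}
\newcommand{\CL}{\mathcal C}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Sim}{\operatorname{Sim}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\dar}{{\downarrow}}

\begin{document}

\title[Irreducible restrictions for classical groups]{Irreducible restrictions for finite classical groups in non-defining characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

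\subsection{Background}
Let $q$ be a power of a prime $p$, let $G$ be a quasisimple classical group over $\FF_q$, and let $\FF$ be an algebraically closed field of characteristic $\ell\neq p$, possibly $\ell=0$. This paper is about the following question. Given an irreducible $\FF G$-module $V$, for which proper subgroups $H$ is $V\dar_H$ still irreducible? The question is central to the Aschbacher--Scott program \cite{A,Sc}. A chain $H<G<GL(V)$ of irreducible groups is one of the main obstructions to the normalizer of $H$ being maximal in a classical group on $V$.

For $G=SL_n(q)$ the answer is known. Kleshchev and Tiep determined the branching from $GL_n(q)$ to $SL_n(q)$ in \cite{KT1} with this application in view, and carried out the classification in \cite{KT2}. Much less is known for the other classical groups. Seitz \cite{Se} listed the possible pairs $(G,H)$ when $H$ is itself of Lie type in characteristic $p$ and $q>3$, but his theorem does not identify the modules. Weil modules are studied in \cite{GMST}, and some groups of small rank have been settled, see for example \cite{SF}. We know of no result which treats arbitrary $H$ and $V$ for unitary, symplectic or orthogonal groups of unbounded rank.

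We prove such a result here. For groups of large dimension, it shows that irreducible restrictions are confined to modules of very small rank and to a short list of subgroups. It holds for all $\ell\ne p$ and all $q$, including $q=2,3$. For large $q$ it applies to every module of rank greater than one.

As for symmetric groups \cite{BK} and in \cite{KT2}, we look for $H$-invariants in $\End(V)$. Seitz \cite{Se} and Magaard and Tiep \cite{MT} found submodules of $\End(V)$ by inducing linear characters from parabolic subgroups, which requires $\FF_q^\times$ to have enough characters. We use instead a family of representations of $GL_6$ or $GL_{10}$ which exists for all $q$ and $\ell$. This turns the problem into a geometric one: to find a totally singular subspace on which $H$ induces a small group.

\subsection{Statement of the main results}\label{SStat}
Let $N$ be an $n$-dimensional symplectic, orthogonal or unitary space of Witt index $m$ over the field $K$. Here $K=\FF_{q^2}$ in the unitary case and $K=\FF_q$ otherwise, and $q$ is odd if $n$ is odd and $N$ is orthogonal. Let $G$ be $Sp_n(q)$, $Spin^\epsilon_n(q)$ or $SU_n(q)$ accordingly. We write $P_j$ for the stabilizer in $G$ of a totally singular $j$-space.

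For a totally singular subspace $U$, let $Z_U$ be the group of unipotent elements which act trivially on $U^\perp$. It is abelian, and its characters are the quadratic, alternating or Hermitian forms on $U$, according as $N$ is symplectic, orthogonal or unitary. Following Howe \cite{H}, we define the {\em rank} $\rk V$ to be the largest rank of a form which occurs in $V\dar_{Z_U}$ for some $U$.

The trivial module is the only irreducible module of rank $0$. Rank $1$ occurs only for unitary groups and for symplectic groups with $q$ odd, and is the rank of the Weil modules. The rank can be as large as about $m$. Modules of bounded rank are the analogues of the $S_n$-modules $D^{(n-j,\mu)}$ with $j$ bounded; see \cite{GH,GLT} for characteristic $0$.

There is an absolute constant $n_0$ for which the following results hold.

\begin{Theorem}\label{T1}
Let $n\geq n_0$, let $V$ be an irreducible $\FF G$-module with $\rk V\geq22$, and let $H$ be a maximal subgroup of $G$ such that $V\dar_H$ is irreducible. Then one of the following holds:
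\begin{enumerate}
\item[{\rm(i)}] $G=Sp_n(q)$, $q$ is even, and $H=O_n^\pm(q)$;
\item[{\rm(ii)}] $G=SU_n(q)$, and $H$ is the stabilizer of a nonsingular point;
\item[{\rm(iii)}] $G$ is orthogonal, and $H$ is $P_{m-1}$, $P_m$, or the stabilizer of a subspace of dimension $1$ or $2$.
\end{enumerate}
\end{Theorem}

If $G$ is orthogonal and $U$ is a singular point, the characters of the unipotent radical of the stabilizer of $U$ are indexed by $\Hom(U,U^\perp/U)$. We say that $V$ {\em has a nonsingular weight} if it affords such a character whose image is a nonsingular point.

\begin{Theorem}\label{T2}
Let $n\geq n_0$ and $q\geq169$. Let $V$ be an irreducible $\FF G$-module with $\rk V\geq2$, and let $H$ be a maximal subgroup of $G$ such that $V\dar_H$ is irreducible. Then one of the following holds:
\begin{enumerate}
\item[{\rm(i)}] $G=Sp_n(q)$, $H=P_m$, and $\rk V=2$;
\item[{\rm(ii)}] $G=SU_n(q)$, $H=P_m$, and $\rk V\leq3$;
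\item[{\rm(iii)}] $G$ is orthogonal, and $H$ is $P_1$, $P_{m-1}$ or $P_m$;
\item[{\rm(iv)}] $G$ is orthogonal, $H$ is the stabilizer of a nonsingular point, and $V$ has no nonsingular weight.
\end{enumerate}
\end{Theorem}

\begin{Corollary}
Let $n\geq n_0$. An irreducible $\FF G$-module $V$ is reducible over every proper subgroup of $G$ in each of the following cases:
\begin{enumerate}
\item[{\rm(i)}] $G=Sp_n(q)$, $q$ is odd, and $\rk V\geq22$;
\item[{\rm(ii)}] $G=Sp_n(q)$ or $SU_n(q)$, $q\geq169$, and $\rk V\geq4$.
\end{enumerate}
\end{Corollary}

As an application of the method, we obtain a result on tensor products, another of the obstructions in the Aschbacher--Scott program. Magaard and Tiep \cite{MT} proved much more for most fields. The point here is that $q=2$ and $q=3$ are included.

\begin{Theorem}\label{T3}
Let $n\geq n_0$. If $V$ and $W$ are irreducible $\FF G$-modules of rank at least $22$, then $V\otimes W$ is reducible.
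\end{Theorem}

These results are not a complete classification. They say nothing about $n<n_0$, about modules of rank $1$, or about modules of rank less than $22$ when $q<169$. For the subgroups which remain on the lists, we obtain only necessary conditions on $V$. Example~\ref{Ex} shows that case (iv) of Theorem~\ref{T2} occurs for modules of arbitrarily large rank. The classification of finite simple groups is used only in Lemma~\ref{LOrder}.

\section{Preliminaries}

\subsection{Notation}
Throughout, $n$ is larger than a suitable absolute constant. We use the following notation in addition to that of \S\ref{SStat}:
\begin{enumerate}
\item[$\Omega$] the image of $G$ in $GL(N)$;
\item[$\bar x$] equals $x^q$ if $N$ is unitary, and $x$ otherwise;
\item[$P_U,Q_U$] the stabilizer of a totally singular subspace $U$, and its unipotent radical;
\item[$H_U$] the subgroup of $GL(U)$ induced by the stabilizer of $U$ in $H$;
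\item[$\Phi(U)$] the set of forms on $U$ which index the characters of $Z_U$;
\item[$\Sim(f)$] the group of linear maps which preserve a form $f$ up to a scalar, called the {\em multiplier}.
\end{enumerate}
The group $G$ acts on $\End(V)$ through $\Omega$. We regard unipotent subgroups of $\Omega$ as subgroups of $G$. A maximal subgroup of $G$ contains $Z(G)$, and we use the same letter for its image in $\Omega$.

The rank of a form is the codimension of its radical; for a quadratic form we mean the singular radical. A quadratic form is {\em nondegenerate} if its polar form is. A form is {\em hyperbolic} if it is an orthogonal sum of hyperbolic planes.

We use the following consequences of Witt's theorem. Every linear isomorphism between totally singular subspaces of dimension at most $22$ is induced by an element of $\Omega$. Totally singular subspaces of the same dimension $j$ are conjugate under $\Omega$, provided that $j<m$ or $N$ is not orthogonal. The stabilizer of any totally singular $U$ induces at least $SL(U)$ on it.

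\subsection{Weights and rank}
Let $V$ be an $\FF G$-module and $U$ a totally singular subspace. Since $\ell\neq p$, we have $V=\bigoplus_{\beta\in\Phi(U)}V_\beta$, where $V_\beta$ is the $\beta$-eigenspace of $Z_U$. We call $\beta$ a {\em weight} of $V$ if $V_\beta\neq0$, and write $E(U,\beta)$ for the projection onto $V_\beta$. Then
\begin{equation}\label{EEq}
gE(U,\beta)g^{-1}=E(gU,g\beta)\qquad(g\in G).
\end{equation}
If $U\subseteq Y$, then $Z_U\leq Z_Y$, and restriction of characters is restriction of forms. So the weights on $U$ are the restrictions of the weights on $Y$.

The group $Q_U/Z_U\cong\Hom(U^\perp/U,U)$ is abelian, with characters indexed by $\Hom(U,U^\perp/U)$. If $U=\langle u\rangle$, we identify both the group and its dual with $U^\perp/U$. If moreover $u\in Y$, then $Z_Y\cap Q_U$ maps onto $Y/U$. A form $\gamma\in\Phi(Y)$ for which $u$ is singular induces on $Y/U$ the character given by pairing with $u$ under $\gamma$.

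\begin{Lemma}\label{LWeights}
Let $V$ be a nontrivial irreducible $\FF G$-module.
\begin{enumerate}
\item[{\rm(i)}] $\rk V\geq1$. If $G$ is orthogonal, or symplectic with $q$ even, then $\rk V\geq2$.
\item[{\rm(ii)}] If $\rk V\geq2$, then $V$ has a nondegenerate weight on every totally singular $2$-space.
\item[{\rm(iii)}] If $\rk V\geq22$, then every $\beta\in\Phi(U)$ is a weight when $\dim U\leq10$, and every hyperbolic $\beta\in\Phi(U)$ is a weight when $\dim U\leq20$.
\item[{\rm(iv)}] If $\rk V\geq r$, where $r\in\{2,22\}$, then $\dim V\geq|K|^{r(m-r)}$.
\end{enumerate}
\end{Lemma}
\begin{proof}
(i) No nontrivial unipotent element acts trivially on $V$, and alternating forms have even rank. If $q$ is even, the quadratic forms of rank at most $1$ are the squares of linear forms. These span a proper subgroup of $\Phi(U)$ when $\dim U=2$, so they cannot account for all the weights.

(ii), (iii) A form of rank at least $2$ has a nondegenerate $2$-dimensional subspace. A form of rank at least $22$ has a hyperbolic subspace of dimension $20$, and every form of dimension at most $10$ embeds in the latter. Now apply Witt's theorem and (\ref{EEq}).

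(iv) Take a weight $\gamma$ on a maximal totally singular subspace $X$ which is nondegenerate on some $r$-dimensional subspace $U$. The group $\Hom(X/U,U)\leq SL(X)$ acts freely on the orbit of $\gamma$, as one sees from the pairing of $U$ with a complement. So there are at least $|K|^{r(m-r)}$ weights on $X$.
\end{proof}

Given $U$, fix a totally singular subspace $U^-$ in duality with it, and put $N^\circ=(U+U^-)^\perp$. We embed $SL(U)$ in $\Omega$ so that it stabilizes $U^-$ and acts trivially on $N^\circ$. Call a subspace {\em graded} if it has the form $U_+\oplus U_0\oplus U_-$ with $U_+\subseteq U$, $U_0\subseteq N^\circ$ and $U_-\subseteq U^-$. The Bruhat decomposition gives:

\begin{Lemma}\label{LCells}
Every totally singular subspace of dimension $\dim U<m$ is conjugate under $Q_U$ to a graded one.\qed
\end{Lemma}

\subsection{Representation theory of $\mathbf{GL_k}$}\label{SSGL}
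The irreducible complex representations of $GL_k(K)$ have the form $L_\CC(s_1,\lambda^{(1)})\circ\dots\circ L_\CC(s_t,\lambda^{(t)})$, in the notation of \cite{KT1}. We call the conjugates over $K$ of the $s_i$ the {\em eigenvalues} of the representation. We need the following standard facts.
\begin{enumerate}
\item[(a)] Harish-Chandra restriction produces no new eigenvalues.
\item[(b)] The eigenvalues of a linear character lie in $K^\times$. Tensoring with a linear character multiplies all eigenvalues by an element of $K^\times$.
\item[(c)] Twisting by $g\mapsto g^{-T}$ inverts the eigenvalues, and twisting by a field automorphism raises them to the corresponding power.
\item[(d)] The characters for which the $\ell'$-parts of the eigenvalues form a given multiset constitute a union of $\ell$-blocks \cite{BM}.
\end{enumerate}

Put $q_*=|K|^{1/2}$ if $|K|$ is a square, and $q_*=|K|$ otherwise. By Zsigmondy's theorem, for each $d\in\{3,5\}$ there is a prime modulo which $q_*$ has order $d$. These two primes are distinct. So we can fix $d\in\{3,5\}$ and a prime $\pi\neq\ell$ such that $q_*$ has order $d$ modulo $\pi$. Let $a\in\bar K^\times$ have order $\pi$. Then $a$ has degree $d$ over $K$, and $a^{q_*}$ is conjugate to $a$ over $K$. Put $k=2d$.

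Let $\CL=\CL_a$ be the set of irreducible characters of $GL_k(K)$ all of whose eigenvalues have $\ell'$-part in $\bigcup_iK^\times a^{q_*^i}$. Since $d$ is odd, $\pi$ does not divide $|K^\times|$, and $-1$ is not a power of $q_*$ modulo $\pi$. Comparing $\pi$-parts, we see that any eigenvalues $b,b'$ of members of $\CL$ satisfy
\begin{equation}\label{EAsym}
b\notin K,\qquad b\,(b')^{q_*^i}\notin K\quad(i\geq0).
\end{equation}

Let $e=e_a$ be the sum of the central idempotents of the characters in $\CL$. By (d), its coefficients lie in the valuation ring $\OL$ of an $\ell$-modular system, so $e$ acts on $\FF GL_k(K)$-modules. (If $\ell=0$, no reduction is needed.) By (b), $e$ is supported on $SL_k(K)$. Being central, $e$ defines an element of the group algebra of $SL(U)$ for every $k$-dimensional space $U$.

\begin{Lemma}\label{LSigma}
There is $\sigma\in\CL$ with the following property. Let $f$ be a hyperbolic form on $U=K^k$ which is alternating, quadratic, or (if $|K|$ is a square) Hermitian. Then $\Sim(f)$ fixes a nonzero vector of $\sigma$.
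\end{Lemma}
\begin{proof}
Let $\rho=L_\CC(a,(1))$, a cuspidal unitary representation of $GL_d(K)$. Scalars act trivially on $\rho$, since $\pi\nmid|K^\times|$. For a $d$-dimensional space $Y$, let $\rho(Y)$ be the corresponding representation of $GL(Y)$. Realize $M=\rho\circ\rho$ as the space of functions $v$ on the $d$-subspaces $Y\subset U$ with $v(Y)\in\rho(Y)\otimes\rho(U/Y)$.

If $Y'$ is a complement to $Y$, then $Y'\cong U/Y$ and $U/Y'\cong Y$. So interchanging the tensor factors turns $v(Y')$ into a vector in $\rho(Y)\otimes\rho(U/Y)$. Let $(Tv)(Y)$ be the sum of these vectors over all $Y'$. The operator $T$ is self-adjoint. As $\rho$ is cuspidal, $1$ and $T$ form a basis of $\End_{GL(U)}(M)$. Counting complements gives $T^2=\lambda T+|K|^{d^2}$ for some scalar $\lambda$. Hence $T$ has two real eigenvalues, with irreducible eigenspaces, and we can label them so that
$$\lambda_1\lambda_2=-|K|^{d^2},\qquad|\lambda_1|\geq|K|^{d^2/2}\geq|\lambda_2|.$$
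Let $\sigma\in\CL$ be the $\lambda_1$-eigenspace.

A quadratic form may be replaced by its polar form. So we may assume that $f$ is alternating, or symmetric with $p$ odd, or Hermitian. Put $g^*=g^{-T}$ in the first two cases. In the third, let $g^*$ be the inverse conjugate transpose. By (c), the twist of $\rho$ by $*$ is dual to $\rho$. So there is a unit vector $\xi\in\rho\otimes\rho$, unique up to a scalar, which is fixed by all pairs $(g,g^*)$. Interchanging the factors multiplies $\xi$ by a sign $\varepsilon$. This sign is the same in the alternating and symmetric cases.

Define $v_f\in M$ as follows. If $Y$ is totally isotropic, choose a basis of $Y$ and the dual basis of $U/Y$, and let $v_f(Y)$ correspond to $\xi$. Otherwise put $v_f(Y)=0$. Since scalars act trivially on $\rho$, the vector $v_f$ is fixed by $\Sim(f)$. Every ordered pair of complementary totally isotropic subspaces contributes $\varepsilon$ to $\langle Tv_f,v_f\rangle$. Therefore
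$$\frac{\langle Tv_f,v_f\rangle}{\langle v_f,v_f\rangle}=\varepsilon|K|^{c},$$
where $|K|^c$ is the number of totally isotropic complements to a given totally isotropic $Y$. In the three cases, $c$ equals $d(d+1)/2$, $d(d-1)/2$ and $d^2/2$ respectively.

This ratio lies between $\lambda_1$ and $\lambda_2$. The alternating case therefore shows that $|\lambda_1|>|K|^{d^2/2}>|\lambda_2|$, and that $\lambda_1$ has the sign $\varepsilon$ of that case. So the ratio differs from $\lambda_2$ in every case: by its sign in the first two, and by its absolute value in the third. Thus $v_f$ has a nonzero component in $\sigma$.
\end{proof}

\section{Invariant endomorphisms}

In this section $V$ is an irreducible $\FF G$-module and $H\leq G$. Suppose that $\Sigma$ is a $G$-set and $E:\Sigma\to\End(V)$ is an equivariant map. Extend $E$ linearly to the module $\FF\Sigma$ of functions on $\Sigma$. If $V\dar_H$ is irreducible, then by Schur's lemma $E(\varphi)$ is a scalar for every $H$-invariant $\varphi$. The functions with scalar image form a $G$-submodule. We shall find in this submodule a function supported over a single subspace $U$, on which $E$ can be evaluated. Write $e_Q$ for the operator of averaging over $Q_U$.

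\subsection{Large fields}
Consider the following three choices of an integer $k$, a homomorphism $\nu:K^\times\to\FF_q^\times$, and an element $c\in\FF_q^\times$.
\begin{enumerate}
\item[(A)] $\rk V\geq2$, $k=2$, and $c$ generates $\FF_q^\times$. Here $\nu(x)=x\bar x$ if $G$ is unitary or is symplectic with $q$ odd, and $\nu(x)=x$ otherwise.
\item[(B)] $G$ is symplectic or unitary, $V$ is nontrivial, $k=1$, $c$ generates $\FF_q^\times$, and $\nu(x)=x\bar x$.
\item[(C)] $G$ is orthogonal, $V$ has a nonsingular weight, $k=1$, $c$ generates the group of squares in $\FF_q^\times$, and $\nu(x)=x^2$.
\end{enumerate}

\begin{Proposition}\label{PLarge}
In each of the cases {\rm(A)}, {\rm(B)}, {\rm(C)}, suppose that $V\dar_H$ is irreducible. Then for every totally singular $k$-space $U$, the order of $\nu(c)$ modulo $\nu(\det H_U)$ is at most $11$.
\end{Proposition}
\begin{proof}
We attach to each weight an invariant $\delta$. In case (A), $\delta$ is the discriminant of $\beta\in\Phi(U)$ if $\beta$ is Hermitian or is quadratic with $q$ odd. It is the alternating form $\beta$, or the polar form of $\beta$, otherwise. In case (B), $\delta=\beta$. In case (C), we use the characters $y\in\Hom(U,U^\perp/U)$ of $Q_U$, and $\delta$ is the pullback of the quadratic form along $y$.

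In all cases $\delta$ lies in a one-dimensional $\FF_q$-space, on which $g\in P_U$ acts as $\nu(\det g|_U)^{-1}$. Let $E(U,\delta)$ be the projection onto the sum of the weight spaces with invariant $\delta$. By hypothesis and Lemma~\ref{LWeights}, $E(U,\delta_0)\neq0$ for some $\delta_0\neq0$.

Let $\Sigma$ be the $G$-orbit of $(U,\delta_0)$. The group $\nu(K^\times)$ acts on $\Sigma$ by scaling $\delta$. This action commutes with $G$ and is simply transitive on the fibre over each subspace. Let $T$ be scaling by $\nu(c)^{-1}$.

Let $\tau$ act as $c$ on $U$, as $1$ on $N^\circ$, and as $c^{-1}$ on $U^-$. The choice of $c$ ensures that $\tau\in\Omega$, and $\tau$ normalizes $Q_U$. On the fibre over a graded subspace, $\tau$ acts as $T^i$, where $i=\dim U_+-\dim U_-$. Hence $\tau=T^i$ on all $Q_U$-invariant functions supported over the $Q_U$-orbit of that subspace. We have $i=k$ for $U$ itself, and $-k\leq i<k$ for the other graded subspaces.

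Let $\varphi$ be the characteristic function of the $H$-orbit of $(U,\delta_0)$, and let $\varphi_U$ be its part over $U$. By Lemma~\ref{LCells},
\begin{equation}\label{EIso}
\prod_{i=-k}^{k-1}(\tau-T^i)\,e_Q\varphi=T^{-k}\prod_{j=1}^{2k}(T^j-1)\,\varphi_U.
\end{equation}
All the functions $T^j\varphi$ are $H$-invariant, so $E$ maps the left side to a scalar.

Now $\varphi_U$ is the characteristic function of an orbit of $\nu(\det H_U)$. Suppose that the order in the statement is at least $12$. Then $\varphi_U,T\varphi_U,\dots,T^{11}\varphi_U$ have disjoint supports. The polynomial $\prod_j(T^j-1)$ has degree at most $10$ and constant term $1$. So the right side of (\ref{EIso}) takes both the values $1$ and $0$ on the fibre over $U$. The corresponding $E(U,\delta)$ are nonzero orthogonal idempotents. Hence the image of the right side is not a scalar, a contradiction.
\end{proof}

\subsection{Arbitrary fields}
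Let $k\in\{6,10\}$, $\CL$ and $e=e_a$ be as in \S\ref{SSGL}. Let $\Sigma$ be the set of all pairs $(U,\beta)$, where $U$ is a totally singular $k$-space and $\beta\in\Phi(U)$. Then
$$\FF\Sigma=\bigoplus_U\FF\Phi(U),\qquad\text{and we put}\qquad I_a=\bigoplus_Ue\,\FF\Phi(U).$$
This is a $G$-submodule of $\FF\Sigma$. It depends on $G$, $\ell$ and $a$, but not on $V$.

\begin{Proposition}\label{PEmbed}
If $\rk V\geq22$, then $E$ induces an embedding of $I_a$ in $\End(V)/\FF\cdot1$.
\end{Proposition}
\begin{proof}
Fix $U$. Let $e_L$ denote the element $e$ of the group algebra of $SL(U)\leq\Omega$. We claim that
\begin{equation}\label{EProj}
e_Le_Q\varphi=\varphi_U\qquad(\varphi\in I_a),
\end{equation}
where $\varphi_U$ is the component of $\varphi$ over $U$.

Grant this, and suppose that $0\neq\varphi\in I_a$ has scalar image. Choose $U$ with $\varphi_U\neq0$. By (\ref{EProj}), the operator $\sum_\beta\varphi(U,\beta)E(U,\beta)$ is a scalar. By Lemma~\ref{LWeights}(iii), no $E(U,\beta)$ vanishes, so $\varphi_U$ is constant. But $e$ kills the trivial module, by (\ref{EAsym}). So $\varphi_U=0$, a contradiction.

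It remains to prove (\ref{EProj}). It is clear for functions supported over $U$. Let $\mathcal B$ be the set of ordered bases of the totally singular $k$-spaces different from $U$, with its right action of $GL_k(K)$. The functions on $\Sigma$ which vanish over $U$ form the module $\FF\mathcal B\otimes_{\FF GL_k(K)}\FF\Phi(K^k)$. So it suffices to show that
$$e_L\,\FF[Q_U\backslash\mathcal B]\,e=0.$$
This is an identity for a permutation bimodule, and the idempotents have coefficients in $\OL$. So we may check it over $\CC$.

Suppose that it fails. By Lemma~\ref{LCells}, it fails on the $SL(U)\times GL_k(K)$-orbit of the class of a basis adapted to a graded subspace $U_+\oplus U_0\oplus U_-\neq U$. By Frobenius reciprocity, there are $\chi,\chi'\in\CL$ such that the bimodule $\chi\dar_{SL(U)}\otimes\chi'$ has a nonzero vector fixed by the stabilizer of that class. Put $i=\dim U_+$, $j=\dim U_-$, and $U_1=U\cap U_-^\perp\supseteq U_+$. Every element of $SL(U)$ which is trivial on $U_+$ and on $U/U_1$ fixes the basis.

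First let $U_0\neq0$, so that $\dim U_1/U_+=k-i-j>0$. The elements just described include the unipotent radical for the flag $U_+\subseteq U_1\subseteq U$, and also $SL(U_1/U_+)$. So the Harish-Chandra restriction of $\chi$ to $GL_i\times GL_{k-i-j}\times GL_j$ has a constituent whose middle factor is a linear character. Then $\chi$ has an eigenvalue in $K$, contrary to (\ref{EAsym}).

Now let $U_0=0$, so that $U_1=U_+$ and $j=k-i>0$. The stabilizer contains the unipotent radical for $U_+\subseteq U$ on the left. It also contains the corresponding unipotent radical on the right, because every map $U_-\to U_+$ is induced by an element of $Z_U$. Moreover, $\operatorname{diag}(1,g)$ with $g\in SL_j(K)$ acts on the basis from the left as $\operatorname{diag}(1,\bar g^{-T})$ does from the right.

It follows that the Harish-Chandra restrictions of $\chi$ and $\chi'$ to $GL_i\times GL_j$ have constituents with second factors $\chi_2$ and $\chi_2'$ such that $\chi_2$ and $g\mapsto\chi_2'(\bar g^{-T})$ have a common constituent on $SL_j(K)$. These two characters then differ by a linear character. By \S\ref{SSGL}(a)--(c), there are eigenvalues $b$ of $\chi$ and $b'$ of $\chi'$ such that $bb'\in K$, or $b(b')^q\in K$ in the unitary case. This again contradicts (\ref{EAsym}).
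\end{proof}

\begin{Corollary}\label{CCrit}
Let $\rk V\geq22$. Suppose that $H_U\leq\Sim(f)$ for some totally singular $k$-space $U$ and some hyperbolic alternating, quadratic or Hermitian form $f$ on $U$. Then $V\dar_H$ is reducible. Moreover, $I_a\neq0$.
\end{Corollary}
\begin{proof}
Let $\sigma$ be as in Lemma~\ref{LSigma}. The set $\Phi(U)$ contains a hyperbolic form, and the stabilizer of this form fixes a nonzero vector of $\sigma$. So $\sigma$ occurs in $\CC\Phi(U)$. As $H_U$ also fixes a nonzero vector of $\sigma$, we have $e(\CC\Phi(U))^{H_U}\neq0$.

The $H_U$-orbit sums form a basis of the space of invariants over any coefficient ring. On the $\OL$-lattice which they span, $e$ acts as a nonzero idempotent, and such an idempotent remains nonzero modulo $\ell$. So there is $\beta$ such that $e$ does not kill the orbit sum of $\beta$ in $\FF\Phi(U)$.

Apply $e$ in each fibre to the characteristic function of the $H$-orbit of $(U,\beta)$. The result is a nonzero $H$-invariant element of $I_a$. By Proposition~\ref{PEmbed}, its image is a nonscalar $H$-endomorphism of $V$. Taking $H=1$ shows that $I_a\neq0$ in all cases.
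\end{proof}

\section{Maximal subgroups}

By Aschbacher's theorem \cite{A}, a maximal subgroup of $\Omega$ belongs to one of the geometric classes $\CL_1,\dots,\CL_8$ or to the class $\mathcal S$ of almost quasisimple irreducible subgroups. We use the description of these classes in \cite[Chapters 1 and 4]{KL}.

\subsection{Small subgroups}
The next lemma is an asymptotic form of Liebeck's bound \cite{Li}, and is proved by his method.

\begin{Lemma}\label{LOrder}
Let $H\leq\Omega$ belong to $\CL_6$, $\CL_7$ or $\mathcal S$. Then $|H|\leq|K|^{3n/2}$, unless $H$ is the normalizer of $A_c$, $c\in\{n+1,n+2\}$, acting on its fully deleted permutation module.
\end{Lemma}
\begin{proof}
In $\CL_6$ we have $|H|\leq|K|\,n^{O(\log n)}$. In $\CL_7$ the space $N$ is a tensor power, and $|H|\leq|K|^{n+O(\sqrt n)}$.

Let $H\in\mathcal S$, and let $S$ be its socle modulo scalars. It is enough to show that $|S|\leq|K|^{n+o(n)}$, since scalars and outer automorphisms then contribute only a factor $|K|^{o(n)}$. Sporadic groups have bounded order. If $S=A_c$ and $N$ is not the fully deleted permutation module, then $c=O(\sqrt n)$, by \cite{J} and \cite[\S5.3]{KL}. If $S$ is of Lie type in characteristic different from $p$, then $|S|\leq n^{O(\log n)}$ by \cite{LS}.

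Finally, let $S$ be of Lie type over $\FF_{p^b}$. Let $D$ be the dimension of the corresponding algebraic group, and $n_1$ the least dimension of a nontrivial module. By Steinberg's theorem, $N\otimes\bar K$ is a tensor product of $s\geq1$ nontrivial Frobenius twists of restricted modules. The Frobenius automorphism of $K$ permutes the factors, so $p^b\leq|K|^s$ (see \cite[\S5.4]{KL}). Thus $|S|\leq|K|^{sD}$ and $n\geq n_1^s$. We have $D\leq n_1^2$ for $S$ of large rank, and $D$ is bounded for $S$ of bounded rank. So $sD=o(n)$ unless $s\leq2$ and $S$ has large rank, which we now assume. If $s=1$, then $N$ is not the natural module, by the definition of $\mathcal S$. By \cite[Theorem 5.1]{Lu}, a nontrivial restricted module other than the natural module and its dual has dimension at least $n_1(n_1-1)/2-2$. In type $A$ its dimension is at least $n_1^2-2$, unless it is an exterior or symmetric square of the natural module or its dual.

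Outside type $A$ we have $D\leq n_1(n_1+1)/2$, and so $sD\leq n+O(\sqrt n)$. In type $A$, two cases remain. In the first, $s=1$ and $N$ is an exterior or symmetric square. As $N$ carries a form, $S$ is unitary and $p^{2b}\leq|K|$. So $|S|\leq|K|^{D/2}\leq|K|^{n+O(\sqrt n)}$. In the second, $s=2$, both factors are twists of the natural module or its dual, and $p^b>|K|$. Then the Frobenius automorphism of $K$ interchanges the factors. If $S$ is unitary, this forces $p^b\leq|K|$. If $S$ is linear, it implies that no twist of $N$ is dual to $N$, so that $N$ carries no form. So the second case does not occur.
\end{proof}

\subsection{Subspaces with small induced group}

\begin{Proposition}\label{PGeom}
Let $k\in\{2,6,10\}$, and let $H$ be a maximal subgroup of $\Omega$. Then one of the following holds.
\begin{enumerate}
\item[{\rm(1)}] $H$ is the stabilizer of a totally singular subspace, of a nonsingular point, or of a nondegenerate subspace of Witt index less than $k/2$; or $q$ is even and $H=O^\pm_n(q)<Sp_n(q)$.
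\item[{\rm(2)}] $|H|\leq|K|^{3n/2}$ if $k=2$, and $|H|\leq|K|^{11n}$ if $k>2$.
\item[{\rm(3)}] $k>2$, and $H_U\leq\Sim(f)$ for some totally singular $k$-space $U$ and some hyperbolic alternating, quadratic or Hermitian form $f$ on $U$.
\item[{\rm(4)}] $k=2$, and there is a totally singular $2$-space $U$ such that the group $\Delta=\det H_U$ satisfies $|\{\pm1\}\Delta|\leq\sqrt q+1$ if $N$ is not unitary, and $|\{x\bar x:x\in\Delta\}|\leq q^{1/3}$ if $N$ is unitary.
\end{enumerate}
\end{Proposition}
\begin{proof}
Suppose that $H_U$ preserves a hyperbolic form with multipliers $\pm1$. Then (3) holds if $k>2$. If $k=2$, then each $x\in\Delta$ is $\pm1$ or has norm $1$ over the subfield of index $2$, so (4) holds. We reach this situation in all cases but the last. Note that nondegenerate Hermitian forms of even dimension are hyperbolic, and that a skew-Hermitian form is a scalar multiple of a Hermitian one. We identify $U$ with $K^k$.

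\smallskip
{\em Case 1: orthogonal decompositions with large summands.} Let $H$ permute the summands of $N=N_1\perp\dots\perp N_t$, where $t\geq2$ and $N_1,N_2$ have Witt index at least $k/2$. Let $f$ be a hyperbolic form of the same kind as that of $N$. Choose isometric embeddings $\iota_1:(K^k,f)\to N_1$ and $\iota_2:(K^k,-f)\to N_2$, and let $U$ be the image of $\iota_1+\iota_2$. The stabilizer of $U$ preserves $\{N_1,N_2\}$, so it preserves $f$ up to sign.

\smallskip
{\em Case 2: many small summands.} Let $H\in\CL_2$ permute isometric summands $N_i$ of Witt index less than $k/2$. Their dimension is at most $k$, so their number is large. Write $K^k=\bigoplus_jU_j$. Here each $U_j$ carries a form $f_j$ and is isometric to a nonsingular line of $N_1$, or to a hyperbolic plane of $N_1$ in the symplectic case.

Every element of $\FF_q$ is a sum of two squares. So for each $j\geq1$ there is a list $c_1,\dots,c_{t_j}$ of nonzero squares with sum $0$, such that $c_1=\dots=c_{3j}=1$ and $3j\leq t_j\leq3j+2$. Embed $U_j$ diagonally in $t_j$ of the summands, so that the induced forms are $c_1f_j,\dots,c_{t_j}f_j$. Use different summands for different $j$. The sum $U$ of the images is totally singular.

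The group $H_U$ permutes the kernels of the nonzero projections $U\to N_i$. These kernels occur with the distinct multiplicities $t_j$, so $H_U$ stabilizes each $U_j$. It then permutes the forms $c_if_j$, among which $f_j$ occurs most often. So $H_U$ preserves each $f_j$. In the orthogonal case it consists of diagonal matrices with entries $\pm1$, and otherwise it preserves the sum of the $f_j$. In either case it preserves a hyperbolic form.

The same construction handles the groups $H\leq\pm S_c$ of Lemma~\ref{LOrder}. If $p$ is odd, let $U_j$ be spanned by a vector whose nonzero coordinates are $\pm\sqrt{c_1},\dots,\pm\sqrt{c_{t_j}}$. If $p=2$, let it be spanned by a vector of weight $4j$. Take the supports to be disjoint. These vectors have coordinate sum zero. An element of $N$ has at most one representative of small support, so the argument applies unchanged.

\smallskip
{\em Case 3: a pair of totally singular subspaces.} Let $H$ stabilize a decomposition $N=X\oplus X'$ into totally singular subspaces. Let $e_i\in X$ and $e_i'\in X'$ be dual bases. Let $(f_{ij})$ be the Gram matrix, over the prime field, of a hyperbolic form which is symmetric if $N$ is symplectic and alternating otherwise. (In characteristic $2$, take it alternating in all cases.) The vectors $e_i+\sum_jf_{ij}e_j'$, $1\leq i\leq k$, span a totally singular subspace $U$. Pairing the $X$-component of one vector with the $X'$-component of another gives a form on $U$ with Gram matrix $(f_{ji})$. The group $H_U$ preserves it up to sign.

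\smallskip
{\em Case 4: field extensions.} Let $H\in\CL_3$. Then $N$ is a space with a form $h$ over an extension $K'$ of $K$ of prime degree $s$. The elements of $H$ are $K'$-semilinear, and preserve $h$ up to the associated automorphism $\gamma$.

First let $h$ be of the same kind as the form on $N$, which is its trace. If $h$ has Witt index less than $k/2$, then $\dim_{K'}N\leq k$. For $k>2$ this gives $|H|\leq n|K|^{10n}$. For $k=2$ the form $h$ is anisotropic, and $|H|\leq2n|K|^n$. So (2) holds.

Otherwise choose $0\neq w\in\FF_{q^s}$ of trace zero. Let $U$ be the $K$-span of $k$ vectors, independent over $K'$, such that $h|_U=wf$ with $f$ hyperbolic over $K$. Then $U$ is totally singular, and $H_U$ preserves $f$ with multipliers $w^\gamma/w$. If $s=2$, these are $\pm1$. If $s\geq3$, we can choose $w$ so that $w^\gamma/w\in K$ implies $w^\gamma=w$. Indeed, if a generator of the Galois group has an eigenvalue $\ne1$ in $\FF_q$, it is diagonalizable with distinct eigenvalues, and we take a sum of two independent eigenvectors of trace zero.

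Next let $s=2$, with $h$ Hermitian and $N$ not unitary. Proceed in the same way. If $N$ is symplectic, take $f$ symmetric and $w=1$. If $N$ is orthogonal, take $f$ alternating and $w^q=-w\neq0$. Again the multipliers are $\pm1$.

\smallskip
{\em Case 5: tensor products.} Let $H\in\CL_4$ preserve $N=A\otimes B$, where $\dim B\geq\sqrt n$. Define $\mu:N\times N\to\End(A)$ by letting $\mu(x\otimes y,x'\otimes y')$ be the map $z\mapsto(y,y')(z,x')x$. If $g=g_A\otimes g_B\in H$, then
$$\mu(gu,gu')=g_A\,\mu(u,u')\,g_A^{-1}.$$
Let $f$ be a hyperbolic form of the same kind as that of $B$. We take $U$ to be the image of a map $x\mapsto a_1\otimes\iota_1x+a_2\otimes\iota_2x$, where $\iota_1,\iota_2:K^k\to B$ are injective.

If $A$ is orthogonal or unitary, let $a_1,a_2$ be orthogonal nonsingular vectors. Let $\iota_1,\iota_2$ have orthogonal images, and induce the forms $f/(a_1,a_1)$ and $-f/(a_2,a_2)$. If $A$ is symplectic, let $a_1,a_2$ be a hyperbolic pair. Let $\iota_1,\iota_2$ have totally isotropic images, with $(\iota_1x,\iota_2y)=f(x,y)$.

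In both cases $U$ is totally singular and $\mu|_U=\pm f\cdot w$. Here $w$ fixes $a_1$, negates $a_2$, and kills $\langle a_1,a_2\rangle^\perp$. So $H_U$ preserves $f$ with multipliers $\lambda$ such that $\lambda w$ is conjugate to $w$. Hence $\lambda=\pm1$.

\smallskip
{\em Case 6: subfields.} Let $H\in\CL_5$. Then $N=N_\#\otimes_{K_0}K$, where $s=[K:K_0]$ is prime, and each $g\in H$ has the form $\lambda g_0$ with $\lambda\in K^\times$ and $g_0$ a similarity of $N_\#$. Let $\theta$ generate the Galois group, acting on $N$ with fixed space $N_\#$. Then $g$ preserves the form $b(u,u')=(u,\theta u')$ up to the scalar $\overline{\lambda^\theta/\lambda}$, whose norm to $K_0$ is $1$. Choose hyperbolic pairs $e_i,e_i'\in N_\#$ for $1\leq i\leq k$, and $w\in K\setminus K_0$. We take $U$ to be spanned by the vectors $e_i+\sum_jC_{ij}e_j'$ for a suitable matrix $C$.

Suppose first that $N$ is unitary and $s=2$. Then $N_\#$ is orthogonal or symplectic, and $b$ is a multiple of the bilinear extension of its form. Let $\epsilon=1$ or $-1$ respectively, and
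$$C=\begin{pmatrix}0&wI\\-\epsilon\bar wI&0\end{pmatrix}.$$
Then $\bar C^T=-\epsilon C$, so $U$ is totally singular. The Gram matrix of $b|_U$ is a nonzero multiple of $C-\bar C$, so $b|_U$ is hyperbolic. The multipliers have norm $1$, and (3) or (4) follows.

In the remaining cases $N_\#$ is of the same kind as $N$. Take $C=wf$, with $f=(f_{ij})$ as in Case 3, and with $w\in\FF_q$ if $N$ is unitary. Then $U$ is totally singular, and $b|_U$ has Gram matrix $\pm(w-w^\theta)f$. If $s=2$, this form is a multiple of a Hermitian form. Its multipliers lie in $K_0$ and have norm $1$, so they are $\pm1$.

Finally let $s$ be odd. Write $\theta'$ for the automorphism $x\mapsto\overline{x^\theta}$. The matrix $x$ of an element of $H_U$ satisfies $x^Tfx^{\theta'}=\mu f$ for a scalar $\mu$. Transposing this equation, and applying $\theta'$ to it, we get
$$(x^{\theta'})^Tfx=\mu f,\qquad(x^{\theta'})^Tfx^{\theta^2}=\mu^{\theta'}f.$$
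So $x^{\theta^2}$ is a multiple of $x$. As $\theta^2$ generates the Galois group, so is $x^\theta$. Hence $x^Tf\bar x$ is a multiple of $f$, and (3) holds if $k>2$. If $k=2$, we take instead a subspace $U$ defined over $K_0$. As $g=\lambda g_0$ is an isometry, $\lambda\bar\lambda\in K_0$. Therefore $\Delta\subseteq K_0$ if $N$ is not unitary, and the norms of the elements of $\Delta$ lie in $K_0\cap\FF_q$ if it is. So (4) holds.

\smallskip
Together with (1) and Lemma~\ref{LOrder}, these cases cover all the classes.
\end{proof}

\section{Main results}

\subsection{Stabilizers of subspaces}
The second part of the next proof is an instance of the exchange of roots, cf. \cite{GRS}.

\begin{Lemma}\label{LPar}
Let $V$ be a nontrivial $\FF G$-module which is irreducible over $P_j$.
\begin{enumerate}
\item[{\rm(i)}] Either $j=m$, or $G$ is orthogonal and $j\in\{1,m-1\}$.
\item[{\rm(ii)}] If $G$ is symplectic, then $\rk V\leq2$. If $G$ is unitary, then $\rk V\leq3$.
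\end{enumerate}
\end{Lemma}
\begin{proof}
By Clifford's theorem, all weights of $V$ on the subspace fixed by $P_j$ have the same rank.

(i) Let $j<m$, and let $\gamma$ be a weight of rank $r>0$ on a maximal totally singular subspace $X$. Then the restrictions of $\gamma$ to the $j$-subspaces of $X$ all have the same rank.

Suppose that $\gamma$ is quadratic or Hermitian. Some restriction has rank $\min(r,j)$. If $r\leq j$, any $j$-subspace of a hyperplane containing the radical has smaller rank. If $r>j$, take a nonzero singular vector $x$ of $\gamma$; any $j$-subspace which contains $x$ and is $\gamma$-orthogonal to $x$ has smaller rank. This is a contradiction. If $\gamma$ is alternating and $2\leq j\leq m-2$, argue in the same way, with $2\lfloor j/2\rfloor$ in place of $j$ in the comparison with $r$, and a totally isotropic $2$-space in place of $x$.

(ii) By (i), $j=m$. Suppose that the bound fails. We first find a singular point $U=\langle u\rangle$ and a singular vector $0\neq y\in U^\perp/U$ such that the eigenspace $V(y)\subseteq V^{Z_U}$ of $Q_U/Z_U$ is nonzero.

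Let $\gamma$ be a weight of maximal rank on $X$. In the symplectic case, take $u$ in a hyperbolic pair for $\gamma$. Then $X/U$ acts nontrivially on $V_\gamma\subseteq V^{Z_U}$, so $V(y)\neq0$ for some $y\neq0$, and all vectors are singular.

In the unitary case, take a $2$-space $U_2\subseteq X$ which is totally isotropic for $\gamma$ and meets its radical trivially. In the same way, $V^{Z_{U_2}}$ affords a character of $Q_{U_2}/Z_{U_2}$ given by an injective map $U_2\to U_2^\perp/U_2$. Its image, being $2$-dimensional, contains a nonzero singular vector. Let $u$ be a preimage of this vector. Restricting the character to $Q_U\cap Q_{U_2}$, we see that $V(y)\neq0$ for some lift $y\in U_2^\perp/U$ of the vector, as required.

Lift $y$ to $N$, and let $X_1$ be a maximal totally singular subspace containing $u$ and $y$. Then $Z_{X_1}$ stabilizes $V(y)$. Let $\gamma_1$ be a weight of $Z_{X_1}$ on $V(y)$. As $X_1\perp y$, the vector $u$ lies in the radical of $\gamma_1$.

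There is a hyperplane $Y$ of $X_1$ with $u\in Y$, $y\notin Y$ and $\rk(\gamma_1|_Y)\geq\rk\gamma_1-1$. To see this, work in $X_1/U$. If the associated bilinear or Hermitian form has a nonzero vector $z$ in its radical, take a hyperplane which contains neither $y$ nor $z$. Otherwise take the hyperplane orthogonal to a nonsingular vector which is not orthogonal to $y$.

Let $X_2=Y\oplus\langle y'\rangle$ be totally singular, with $(y,y')\neq0$. The part of $Z_{X_2}\cap Q_U$ corresponding to $\langle y'\rangle$ acts on $V(y)$ by a nontrivial character. So $V$ has a weight $\gamma_2$ on $X_2$ which agrees with $\gamma_1$ on $Y$ and pairs $u$ nontrivially with $y'$. Then
$$\rk\gamma_2=\rk(\gamma_1|_Y)+2>\rk\gamma_1.$$
Since $X_1$ and $X_2$ are conjugate, this contradicts the first sentence of the proof.
\end{proof}

\begin{Lemma}\label{LSmall}
Let $\rk V\geq22$, and let $H$ be the stabilizer of a nondegenerate subspace $N_1$ of dimension $j\leq10$. If $V\dar_H$ is irreducible, then either $G$ is unitary and $j=1$, or $G$ is orthogonal and $j\leq2$.
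\end{Lemma}
\begin{proof}
Suppose not. Let $\Omega_1\leq\Omega$ be the group $Sp(N_1)$, $SU(N_1)$ or $\Omega(N_1)$, acting trivially on $N_1^\perp$. Let $G_1$ be its preimage in $G$. Then $G_1\lhd H$, and a Sylow $p$-subgroup $S$ of $G_1$ is nontrivial. The kernel $Z$ of $G\to\Omega$ acts on $V$ by a character $\zeta$.

Choose a totally singular subspace $U\subseteq N_1^\perp$ of dimension $2j$. By Lemma~\ref{LWeights}(iii), $V$ has a hyperbolic weight $\beta$ on $U$. Let $U_1\subset U$ be a $j$-space which is totally singular for $\beta$. Let $R\leq Q_U$ and $R_1\leq Q_{U_1}$ be the subgroups which act trivially on $U^\perp\cap N_1^\perp$ and on $U_1^\perp\cap N_1^\perp$ respectively. Then $R/Z_U\cong N_1\otimes U$ and $R_1/Z_{U_1}\cong N_1\otimes U_1$. Both $R$ and $G_1$ stabilize $V_\beta$, and $Z_{U_1}$ acts trivially on it.

On $V_\beta$, commutators in $R$ act through the product of the form on $N_1$ with $\beta$ (or its polar form), which is nondegenerate. So conjugation by $R$ permutes the characters of $R_1/Z_{U_1}$ transitively, and all of them occur in $V_\beta$. As $\dim U_1=\dim N_1$, the group $\Omega_1$ has a regular orbit on these characters. Hence $V\dar_{G_1}$ contains $\Ind_Z^{G_1}\zeta$. In particular, every irreducible $G_1$-module on which $Z$ acts by $\zeta$ is a constituent of $V$.

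By Clifford's theorem, all these modules are conjugate under $H$. So the ratio $\dim M^S/\dim M$ is the same for all nonzero $G_1$-modules $M$ on which $Z$ acts by $\zeta$. For $M=\Ind_Z^{G_1}\zeta$ it equals $1/|S|$. For $M=\Ind_{SZ}^{G_1}\zeta$ it is larger, since $S$ does not act freely on $G_1/SZ$. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{T1}}
Apply Proposition~\ref{PGeom} with the value $k\in\{6,10\}$ fixed in \S\ref{SSGL}. Since $m\geq(n-2)/2$, Lemma~\ref{LWeights}(iv) gives
$$|H|\geq(\dim V)^2\geq|K|^{22n-1012},$$
where $H$ is regarded as a subgroup of $G$. As $|Z|\leq2$ and $n$ is large, this excludes alternative (2). Corollary~\ref{CCrit} excludes alternative (3). So (1) holds.

If $H$ is parabolic, Lemma~\ref{LPar} shows that $G$ is orthogonal and $H$ is $P_1$, $P_{m-1}$ or $P_m$. A nondegenerate subspace of Witt index less than $k/2$ has dimension at most $10$, so Lemma~\ref{LSmall} applies to its stabilizer. The remaining subgroups in (1) appear in the theorem.\qed

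\subsection{Proof of Theorem~\ref{T2}}
Apply Proposition~\ref{PGeom} with $k=2$. By Lemma~\ref{LWeights}(iv), $|H|\geq|K|^{2n-12}$, which excludes alternative (2).

Suppose that (4) holds, and use case (A) of Proposition~\ref{PLarge}. The order of $\nu(c)$ modulo $\nu(\Delta)$ is at least $(q-1)/(\sqrt q+1)=\sqrt q-1$ if $N$ is not unitary. It is at least $(q-1)/(2q^{1/3})$ if $N$ is unitary. Both numbers are at least $12$, since $q\geq169$. This is a contradiction, so (1) holds.

If $H$ is parabolic, Lemma~\ref{LPar} gives one of the conclusions (i)--(iii). We go through the other subgroups in (1).

Let $H$ be the stabilizer of an anisotropic plane $N_1$ in an orthogonal space. The construction in Case 1 of Proposition~\ref{PGeom}, with $f$ the form on $N_1$, gives a subspace $U$ with $\det H_U\subseteq\{\pm1\}$. This contradicts Proposition~\ref{PLarge}(A).

Let $H=O_n^\pm(q)<Sp_n(q)$, and let $u$ be a vector on which the quadratic form of $H$ is nonzero. Then $H_{\langle u\rangle}=1$, contrary to Proposition~\ref{PLarge}(B).

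Finally let $H$ be the stabilizer of a nonsingular point $\langle z\rangle$. Choose a singular vector $u$ with $(u,z)\neq0$. The group $H$ acts on $z$ by scalars $x$ with $x\bar x=1$, so the same is true for $H_{\langle u\rangle}$. If $G$ is unitary, this contradicts Proposition~\ref{PLarge}(B). If $G$ is orthogonal, then in case (C) the element $\nu(c)$ has order at least $(q-1)/4\geq12$. So Proposition~\ref{PLarge}(C) shows that $V$ has no nonsingular weight, which is (iv).\qed

\begin{Example}\label{Ex}
{\rm Let $G=Spin_{2m}^+(q)$ and $\ell=0$. Let $\chi$ be a linear character of $P_m$ obtained by composing the half-spin weight with a character of $\FF_q^\times$ of order greater than $2$. Put $V=\Ind_{P_m}^G\chi$. The subgroup $H=Spin_{2m-1}(q)$ is transitive on $G/P_m$, and $H\cap P_m$ is the stabilizer in $H$ of a maximal totally singular subspace. The stabilizer of $\chi$ in the Weyl group of $H$ is the Weyl group of the Levi factor of $H\cap P_m$. So the Mackey formula shows that $V\dar_H$ is irreducible. On the other hand, $Z_U$ has a regular orbit on $G/P_m$ for a suitable maximal totally singular $U$, so $\rk V\geq m-1$.}
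\end{Example}

\section{An application: tensor products}

\noindent{\bf Proof of Theorem~\ref{T3}.}
The element $a^{-1}$ satisfies the same conditions in \S\ref{SSGL} as $a$, and $e_{a^{-1}}$ is the image of $e_a$ under $g\mapsto g^{-1}$. Since $\FF\Sigma$ is a permutation module, it follows that $I_a^*\cong I_{a^{-1}}$. By Proposition~\ref{PEmbed}, $I_{a^{-1}}$ embeds in the self-dual module $\End(W)$. So $I_a$ is a quotient of $\End(W)$, and we obtain $G$-homomorphisms
$$\End(W)\twoheadrightarrow I_a\hookrightarrow\End(V).$$
By Corollary~\ref{CCrit}, $I_a\neq0$, and by Proposition~\ref{PEmbed} its image contains no nonzero scalar. So the composite is linearly independent of the homomorphism $x\mapsto\operatorname{tr}(x)\cdot1$. Therefore
$$\dim\End_G(V\otimes W)=\dim\Hom_G(\End(W),\End(V))\geq2,$$
and $V\otimes W$ is reducible.\qed

\end{document}
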